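\documentclass[preprint]{elsarticle}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition}{Definition}
\newtheorem*{definitions}{Definitions}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathfrak{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{Factoring Suffices for Additively Homomorphic Encryption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an additively homomorphic public-key cryptosystem that is semantically secure if RSA moduli are hard to factor. It gives single-server private information retrieval from an $n$-bit database with communication $n^\epsilon$ under the same assumption. If factoring needs slightly more than polynomial time, we also obtain lossy trapdoor functions, and retrieval with communication polynomial in $\log n$ and the security parameter. The proofs turn an attacker into a test for whether the unknown prime factors split completely in a cyclic number field.
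\end{abstract}
\maketitle

\section{Introduction}

The weakest assumption on which a cryptosystem with public modulus $N=pq$ and secret key $(p,q)$ can rest is that $N$ is hard to factor. For some purposes it is enough. It gives the trapdoor function of Rabin \cite{rabin} and the semantically secure encryption of Blum and Goldwasser \cite{blumgold}. The situation is different if we ask that anyone be able to combine encryptions of $a$ and $b$ into an encryption of $a+b$. The systems of Goldwasser and Micali \cite{gm}, Benaloh \cite{benaloh} and Paillier \cite{paillier} allow this, but each assumes that some kind of power residue is hard to recognize. None of these assumptions is known to follow from the hardness of factoring. For quadratic residues the question appears in the problem list of Adleman and McCurley \cite{amc}.

The same gap occurs in two related problems. The first is private information retrieval, in which a client reads one bit of an $n$-bit database without the server learning which. Kushilevitz and Ostrovsky \cite{ko97} achieved communication $n^\epsilon$ from quadratic residuosity. Polylogarithmic communication was later obtained from the $\Phi$-hiding assumption \cite{cms} and from quadratic residuosity \cite{tdh}. From factoring alone, the best protocol known to us is the one that works with any trapdoor permutation \cite{ko00}, and it sends $n-o(n)$ bits. Haitner, Hoch and Segev \cite{hhs} proved a linear lower bound for black-box constructions of that kind.

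The second is the construction of the lossy trapdoor functions of Peikert and Waters \cite{pw}. These are known from quadratic and composite residuosity \cite{fgkrs}, \cite{ho}. Yamakawa, Yamada, Hanaoka and Kunihiro \cite{yyhk} obtained a weaker, adversary-dependent variant from the hardness of factoring moduli of a special form.

This paper obtains homomorphic encryption and retrieval with communication $n^\epsilon$ from the standard factoring assumption. Lossy trapdoor functions and polylogarithmic retrieval follow from a slightly superpolynomial form of it. We do not prove that quadratic residuosity in $\Z/N\Z$ is as hard as factoring, and our constructions, while polynomial, are far from practical.

We work modulo $N$ in the ring of integers of a cyclic field. Depending on whether $p$ and $q$ split in the field, a ciphertext either determines the message or is independent of it. An attacker therefore reveals how $p$ and $q$ split, and this is a statement about their residues modulo the conductor. Enough such statements determine $p$ and $q$.

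The recovery of a divisor from its character values comes from the primality test of Adleman, Pomerance and Rumely \cite{apr}. Adleman and McDonnell \cite{amd} used higher reciprocity to obtain a slightly superpolynomial factoring algorithm from an oracle for power residuosity. A recent preprint \cite{symmetry} reads the same character values from cyclic algebras over $\Z/N\Z$, given an oracle for a question about automorphisms. Rings of Gaussian periods modulo $N$ were used for factoring by Bach and Shallit \cite{bs}, and keys whose behavior depends on a hidden congruence for $p$ appear in \cite{cms}. Our contribution is to build cryptosystems for which every attacker supplies a suitable oracle and, in the first theorem, to make the reduction polynomial.

\section{Background}

Throughout, $\lambda$ is a security parameter, and $\lambda$ and $L$ are assumed to be large. An algorithm is {\bf efficient} if it is probabilistic and runs in time $\lambda^{O(1)}$. A quantity is {\bf negligible} if it is $O(\lambda^{-c})$ for every $c$. Two distributions are {\bf indistinguishable} if, for every efficient algorithm, the probabilities of accepting a sample from each differ negligibly. Rejection sampling is always cut off after polynomially many trials, and we ignore the resulting failures, which have exponentially small probability.

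\begin{definitions}
An {\bf RSA modulus of size $L$} is a product $N=pq$ of two distinct primes in $(2^{L-1},2^L)$. For a prime $e$, it is an {\bf $e$-modulus} if $p\equiv q\equiv 3\bmod 4$ and $p\equiv q\equiv 1\bmod e$. A random modulus of either kind is obtained by choosing $(p,q)$ uniformly.

{\bf Assumption F} states that, for every $C$, a probabilistic algorithm with running time $L^C$ factors a random RSA modulus of size $L$ with probability less than $L^{-C}$, for all large $L$.

{\bf Assumption F$^+$} is the same statement with running time $L^{C\log\log L}$.
\end{definitions}

Assumption F is the usual factoring assumption. For comparison with F$^+$, the number field sieve has heuristic running time $\exp(L^{1/3+o(1)})$.

\begin{definition}
A {\bf homomorphic cryptosystem} over $\Z/e\Z$ is an efficient algorithm that generates a public key and a secret key. The public key describes a finite abelian group $\mathcal{C}$, whose elements are strings of length $\lambda^{O(1)}$ and can be multiplied efficiently. The secret key allows efficient evaluation of a surjective homomorphism $\Dec:\mathcal{C}\to\Z/e\Z$. The public key allows efficient sampling of $\Enc(b)$, the uniform distribution on $\Dec^{-1}(b)$. The system is {\bf secure} if $\Enc(0)$ and $\Enc(1)$ are indistinguishable given the public key.
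\end{definition}

Raising a ciphertext to the power $b$ and multiplying by a fresh $\Enc(0)$ sends $\Enc(0)$ to $\Enc(0)$ and $\Enc(1)$ to $\Enc(b)$. Security therefore implies semantic security for all messages.

\begin{definitions}
In a {\bf private information retrieval protocol}, a client holding an index $i\le n$ sends one query to a server holding $x\in\{0,1\}^n$, and computes $x_i$ from the answer. For $n\le\lambda^{O(1)}$, both parties must be efficient, and the queries for any two indices chosen by an attacker must be indistinguishable. The {\bf communication} is the total length of query and answer.

A family of {\bf lossy trapdoor functions} with input length $k$ and {\bf leakage} $B$ consists of two efficient samplers, with indistinguishable outputs, for efficiently computable functions on $\{0,1\}^k$. The first produces injective functions, and retains a trapdoor that inverts them efficiently. The second produces functions with at most $2^B$ values.
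\end{definitions}

\begin{theorem}\label{thm:main}
Under Assumption F, there is a homomorphic cryptosystem over $\Z/e\Z$ for each prime $e\le\lambda$, secure uniformly in $e$. For each fixed $d$, there is a private information retrieval protocol with communication $n^{1/d}\lambda^{O(d)}$.
\end{theorem}

Taking $d$ large and $\lambda$ a small power of $n$ gives communication $n^\epsilon$. Running the systems for all primes $e\le\lambda$ side by side gives addition modulo an integer of size $\exp((1+o(1))\lambda)$.

\begin{theorem}\label{thm:second}
Under Assumption F$^+$, there is a polynomial $B(\lambda)$ such that lossy trapdoor functions with leakage $B(\lambda)$ exist for every polynomial input length. There is also a private information retrieval protocol with communication $(\lambda\log n)^{O(1)}$.
\end{theorem}

Both proofs have three parts. We attach to each of many Dirichlet characters $\chi$ a small cryptosystem whose behavior depends on $\chi(p)$ and $\chi(q)$. We show that $N$ can be factored by anyone who knows this behavior for all $\chi$. Finally, since we cannot tell which of the small systems is secure, we share the message among all of them.

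\section{Splitting of Primes}

\begin{definitions}
A Dirichlet character $\chi$ is {\bf admissible} if its modulus $r$ is odd and squarefree and its order $m$ is odd and greater than $1$. Let $K_\chi$ be the subfield of $\Q(\zeta_r)$ fixed by the kernel of $\chi$, and let $\OO_\chi$ be its ring of integers. The Galois group $\Gamma$ of $K_\chi$ is cyclic of order $m$. For each prime $\ell\mid m$, fix $\tau_\ell\in\Gamma$ of order $\ell$, and put
$$\theta_\chi=\prod_{\ell\mid m}(\tau_\ell-1)\in\Z[\Gamma].$$
\end{definitions}

Since $r$ is squarefree, the primitive $r$th roots of unity form a basis of $\Z[\zeta_r]$. Their sums over the cosets of the kernel of $\chi$, the Gaussian periods, thus form a basis of $\OO_\chi$. The multiplication table and the action of $\Gamma$ on this basis can be computed in time $r^{O(1)}$.

A prime $p\nmid r$ is unramified in $K_\chi$, and its Frobenius element has the same order $f$ as $\chi(p)$. Hence
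\begin{equation}\label{eq:split}
\OO_\chi/p\OO_\chi\cong(\F_{p^f})^{m/f}.
\end{equation}
In particular, $p$ splits completely exactly when $\chi(p)=1$.

\begin{lemma}\label{lem:power}
Let $e$ be prime, let $\chi$ be admissible with modulus $r$, and let $p\nmid r$ be a prime with $p\equiv1\bmod e$. Choose $\gamma$ uniformly from $(\OO_\chi/p\OO_\chi)^*$, and put $\beta=\gamma^{\theta_\chi}$.

1) If $\chi(p)\ne1$, then $\beta$ is an $e$th power.

2) If $\chi(p)=1$, then for each prime $\pp\mid p$, the probability that $\beta$ is an $e$th power modulo $\pp$ is $1/e$.
\end{lemma}
\begin{proof}
In the first case, let $\ell$ be a prime dividing the order of $\chi(p)$. The group $\Gamma$ has only one subgroup of order $\ell$, so $\tau_\ell$ is a power of the Frobenius element. It therefore acts on $\OO_\chi/p\OO_\chi$ as $x\mapsto x^{p^j}$ for some $j$. For some unit $\delta$ we have $\beta=\delta^{\tau_\ell-1}=\delta^{p^j-1}$, and $e\mid p^j-1$.

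In the second case, the primes $\sigma^{-1}\pp$ for $\sigma\in\Gamma$ are distinct. By the Chinese remainder theorem, the residues $\sigma(\gamma)\bmod\pp$ are independent and uniform in $\F_p^*$. When expanded, $\theta_\chi$ is a non-empty sum of distinct elements of $\Gamma$ with coefficients $\pm1$. So $\beta\bmod\pp$ is uniform in $\F_p^*$.
\end{proof}

The next lemma moves this dichotomy from the random element $\beta$ to the fixed element $-1$. It is needed only for Theorem~\ref{thm:second}.

\begin{lemma}\label{lem:minus}
Let $\chi$ be admissible of prime order $\ell$, let $N=pq$ be a $2$-modulus coprime to the modulus of $\chi$, and let $A=\OO_\chi/N\OO_\chi$. Let $k$ be least with $2^k\ge16\ell$. Choose $\gamma_1,\dots,\gamma_k$ independently and uniformly from $A^*$, and put $\beta_i=\gamma_i^{\theta_\chi}$ and
$$R=A[Y_1,\dots,Y_k]/(Y_1^2-\beta_1,\dots,Y_k^2-\beta_k).$$
Then $R$ is a product of fields and is free of rank at most $32\ell^2$ over $\Z/N\Z$.

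1) If $\chi(p)\ne1$ and $\chi(q)\ne1$, then the group of squares in $R^*$ has odd order. In particular, it does not contain $-1$.

2) If $\chi(p)=\chi(q)=1$, then $-1$ is a square in $R$ with probability at least $7/8$.
\end{lemma}
\begin{proof}
The rank is $2^k\ell$. Each $Y_i^2-\beta_i$ is separable over each field factor of $A$, so $R$ is a product of fields.

In the first case, every $\beta_i$ is a square in $A$ by Lemma~\ref{lem:power}, so $R\cong A^{2^k}$. Each field factor has $p^\ell$ or $q^\ell$ elements. Both numbers are $3\bmod4$, because $\ell$ is odd.

In the second case, $A\cong\F_p^{\,\ell}\times\F_q^{\,\ell}$. In a given factor, all of the $\beta_i$ are squares with probability $2^{-k}$. With probability at least $1-2\ell\cdot2^{-k}\ge7/8$, this happens in no factor. Every field factor of $R$ then contains $\F_{p^2}$ or $\F_{q^2}$, and so contains a square root of $-1$.
\end{proof}

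We now show that splitting information determines the factors. We need two classical results, both of which can be found in \cite{ik}. By Linnik's theorem, the least prime that is $1\bmod a$ is at most $a^{O(1)}$. By the Siegel--Walfisz theorem, for each fixed $C$ and uniformly for $a\le L^C$, each reduced class modulo $a$ contains a proportion $(1+o(1))/\phi(a)$ of the primes in $(2^{L-1},2^L)$.

The fields in which $p$ splits do not distinguish $p$ from a power $p^j$ that generates the same group of residues. We remove this ambiguity by using the fields in which $q$ splits together with the known product $pq$.

\begin{lemma}\label{lem:lines}
Let $m>1$ and $V=(\Z/m\Z)^2$. For $u\in V$, let $u^\perp=\{a\in V:a\cdot u=0\}$. Suppose that $u,w$ is a basis of $V$, and that $P,Q\in V$ satisfy
$$P+Q=u+w,\qquad P^\perp\cup Q^\perp=u^\perp\cup w^\perp.$$
Then $\{P,Q\}=\{u,w\}$.
\end{lemma}
\begin{proof}
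A subgroup contained in the union of two subgroups is contained in one of them. Both $u^\perp$ and $w^\perp$ have $m$ elements, while $P^\perp$ and $Q^\perp$ have at least $m$. So each of $P^\perp,Q^\perp$ equals one of $u^\perp,w^\perp$. Since $u^\perp\ne w^\perp$, both occur, and we may assume that $P^\perp=u^\perp$ and $Q^\perp=w^\perp$. Taking annihilators gives $\langle P\rangle=\langle u\rangle$ and $\langle Q\rangle=\langle w\rangle$. Then $P-u=w-Q$ lies in $\langle u\rangle\cap\langle w\rangle=0$.
\end{proof}

\begin{theorem}\label{thm:union}
Let $e\le L$ be prime. In time $L^{O(1)}$ one can compute a family $\X_1$ of admissible characters, with moduli $L^{O(1)}$, for which the following hold when $N=pq$ is a random $e$-modulus of size $L$.

1) For each $\chi\in\X_1$, we have $\chi(p)=1$ with probability at least $L^{-3}$.

2) A polynomial-time algorithm that is given $N$ and the set
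$$\{\chi\in\X_1:\chi(p)=1\text{ or }\chi(q)=1\}$$
factors $N$ with probability at least $1/\log L$.
\end{theorem}
\begin{proof}
Let $s$ run over the first $L^2$ primes that are $3\bmod4$ and different from $3$ and $e$. Then $s\ll L^2\log L$, and $m=(s-1)/2$ is odd and greater than $1$. Let $s'$ be the least prime that is $1\bmod 4em$. It differs from $s$ and $e$, and $s'\le L^{O(1)}$ by Linnik's theorem. Taking indices with respect to primitive roots modulo $s$ and $s'$, and reducing them modulo $m$, gives a surjective homomorphism
$$v_s:(\Z/ss'\Z)^*\to(\Z/m\Z)^2.$$
Let $\X_1$ consist of the characters
$$\chi_{s,a}(x)=\exp\bigl(2\pi i\,a\cdot v_s(x)/m\bigr),\qquad 0\ne a\in(\Z/m\Z)^2.$$

By the Siegel--Walfisz theorem, the pair $(v_s(p),v_s(q))$ takes each value with probability $(1+o(1))m^{-4}$, uniformly in $s$ and $e$. Thus $\chi_{s,a}(p)=1$ with probability at least $(1+o(1))/m$, which proves the first statement.

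Call $s$ good if $v_s(p),v_s(q)$ is a basis of $(\Z/m\Z)^2$. This has probability
$$(1+o(1))\prod_{\ell\mid m}\Bigl(1-\frac1\ell\Bigr)\Bigl(1-\frac1{\ell^2}\Bigr)\gg\frac{\phi(m)}m\gg\frac1{\log\log L},$$
which exceeds $2/\log L$. The proportion of good $s$ lies in $[0,1]$ and has mean at least $2/\log L$. So it is at least $1/\log L$ with probability at least $1/\log L$. In that event the product of the good $s$ exceeds $2^{2L+1}>p^2+q^2$.

For each $s$, the given set determines $v_s(p)^\perp\cup v_s(q)^\perp$. We search all $u\in(\Z/m\Z)^2$ for one such that $u$ and $w=v_s(N)-u$ form a basis and $u^\perp\cup w^\perp$ is this union. If $s$ is good, the search succeeds. Whenever it succeeds, Lemma~\ref{lem:lines} shows that $\{u,w\}=\{v_s(p),v_s(q)\}$. The first coordinate of $v_s(x)$ determines $x^2\bmod s$, so we learn $p^2+q^2\bmod s$.

The Chinese remainder theorem now gives $p^2+q^2$. From $(p\pm q)^2=p^2+q^2\pm2N$ we find $p$ and $q$.
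\end{proof}

\section{Prachar's Argument}

Lemma~\ref{lem:minus} says nothing about fields in which just one of $p$ and $q$ splits. For Theorem~\ref{thm:second} we will therefore learn only the group that $p$ and $q$ generate together, and we must search through it. This is feasible if the modulus is large and its group of units has small exponent. Such moduli come from the pigeonhole argument of Prachar \cite{prachar}, in the following sharpened form.

\begin{theorem}[{\cite[Theorem 3]{apr}}]\label{thm:apr}
There is a constant $c_0$ such that, for all large $x$, some squarefree integer $t\le(\log x)^{c_0\log\log\log x}$ satisfies
$$\prod_{\substack{s\text{ prime}\\ s-1\mid t}}s>x.$$
\end{theorem}

The second part of the next theorem is a variant of the final step of the test in \cite{apr}; compare also \cite{amd} and \cite{symmetry}.

\begin{theorem}\label{thm:both}
In time $L^{O(\log\log L)}$ one can compute a family $\X_2$ of admissible characters of prime order, with moduli $L^{O(\log\log L)}$, for which the following hold.

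1) If $\chi\in\X_2$ and $N=pq$ is a random $2$-modulus of size $L$, then with probability at least $1/10$ we have $\chi(p)\ne1$ and $\chi(q)\ne1$.

2) Every $2$-modulus $N=pq$ of size $L$ can be factored in time $L^{O(\log\log L)}$, given the set
$$\mathcal{Z}=\{\chi\in\X_2:\chi(p)=\chi(q)=1\}.$$
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:apr} with $x=2^{2L+1}$. Then $t\le L^{O(\log\log L)}$, and $t$ can be found by trial. Let $M$ be the product of the odd primes $s$ with $s-1\mid t$. We have $M>2^{2L}$, and $M$ is coprime to $N$ because $t+1<2^{L-1}$. Let $\X_2$ consist of the characters of odd prime order whose modulus is a divisor of $M$ with at most three prime factors. There are $t^{O(1)}$ of them.

Let $\chi\in\X_2$ have order $\ell$ and modulus $r$. The primes $p\equiv3\bmod4$ with $\chi(p)=1$ lie in $\phi(r)/\ell$ classes modulo $4r$. By the Brun--Titchmarsh inequality \cite{mv}, an interval of length $y>4r$ contains at most $2y/(\phi(4r)\log(y/4r))$ primes from each class. Take $y=2^{L-1}$. Among the primes in $(y,2y)$ that are $3\bmod4$, the proportion with $\chi(p)=1$ is then at most $2/\ell+o(1)\le2/3+o(1)$. This proves the first statement.

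For an odd prime $\ell\mid t$, the characters modulo $M$ of order dividing $\ell$ form a vector space over $\F_\ell$. It has a basis consisting of one character modulo $s$ for each prime $s\mid M$ with $\ell\mid s-1$. The linear map $\chi\mapsto(\chi(p),\chi(q))$ has rank at most $2$, so its image is spanned by the images of at most two basis vectors. Its kernel is therefore spanned by vectors with at most three nonzero coordinates. Since $t$ is squarefree, it follows that $\mathcal{Z}$ generates the group of all characters modulo $M$ that have odd order and are trivial at $p$ and $q$.

The exponent of $(\Z/M\Z)^*$ divides $t$, so the squares form its largest subgroup $W$ of odd order. By duality,
$$\{w\in W:\chi(w)=1\text{ for all }\chi\in\mathcal{Z}\}=\langle p^2,q^2\rangle.$$
This group has at most $t^2$ elements. We can list them in time $(tL)^{O(1)}$ using tables of indices modulo each $s$, linear algebra over each $\F_\ell$, and the Chinese remainder theorem. Since $p^2<M$, one element has least positive residue $p^2$, and its greatest common divisor with $N$ is $p$.
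\end{proof}

\section{Amplification}

An attacker may succeed on only a small fraction of keys, whereas Theorems~\ref{thm:union} and~\ref{thm:both} need an answer for every character at the same modulus $N$. We close this gap by adapting Yao's amplification of one-way functions \cite{yao}.

Let $L=L(\lambda)\le\lambda$ be efficiently computable, with $L/\log\lambda\to\infty$, and let $e\le L$ be prime. In this section $N$ is always an $e$-modulus of size $L$.

\begin{definitions}
A {\bf key} over $N$ is a pair $(R,u)$ with $u\in R^*$. Here $R$ is a product of fields which is free of rank $\lambda^{O(1)}$ over $\Z/N\Z$, and it is given by $N$ and a multiplication table. The key is {\bf blind} if $u$ is an $e$th power.

A {\bf key family} consists of an efficiently computable list $\X$ of {\bf types}, an efficient algorithm $S(\chi,N)$ that samples a key of type $\chi\in\X$ over $N$ without using the factors of $N$, and a class of {\bf valid} keys of each type. We require that no valid key is blind, that validity can be decided efficiently given the factors of $N$, and that for each $\chi$ and random $N$ the key $S(\chi,N)$ is valid with probability at least $\lambda^{-O(1)}$.
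\end{definitions}

A uniform element of $R$ is a unit with probability $1-o(1)$, and units are recognized and inverted by means of determinants. So we can sample $R^*$ uniformly without factoring $N$. Let $\mathcal{K}_\chi$ be the distribution of $S(\chi,N)$, for random $N$, conditioned on validity. It can be sampled efficiently, along with the factors of $N$.

From a key family we form the {\bf combined system}. Put $\rho=8\lambda^3|\X|$ and $J=\rho|\X|$. The public key is a list
$$\kappa=\bigl((R_1,u_1),\dots,(R_J,u_J)\bigr)$$
containing $\rho$ samples from each $\mathcal{K}_\chi$, all independent and each with its own modulus. To encrypt $b\in\Z/e\Z$, choose $b_1,\dots,b_J\in\{0,\dots,e-1\}$ uniformly subject to $\sum b_j\equiv b\bmod e$, choose each $x_j$ uniformly from $R_j^*$, and output
\begin{equation}\label{eq:enc}
\Enc(b)=\bigl(u_1^{b_1}x_1^e,\dots,u_J^{b_J}x_J^e\bigr).
\end{equation}

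\begin{proposition}\label{prop:amp}
Fix a key family, an efficient algorithm $D$ and a constant $c$. There is an efficient algorithm that maps $(\lambda,e,N)$ to a set $\mathcal{Y}\subset\X$, with the following property. Suppose that, for a given $e$ and large $\lambda$, the algorithm $D$ distinguishes $\Enc(0)$ from $\Enc(1)$ in the combined system with advantage at least $\lambda^{-c}$. Then for random $N$, with probability at least $1-2\lambda^{-2}$,

1) $\mathcal{Y}$ contains every $\chi$ for which $S(\chi,N)$ is valid with probability at least $1/2$, and

2) $\mathcal{Y}$ contains no $\chi$ for which $S(\chi,N)$ is blind with probability at least $7/8$.

\noindent In these two conditions $N$ is fixed, and the probability is over the choices of $S$.
\end{proposition}
\begin{proof}
Put $\epsilon=\lambda^{-c}$. Formula \eqref{eq:enc} makes sense for any list $\kappa$ of keys, valid or not, and we may assume that $D$ halts in polynomial time on every input. Let
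$$\Delta(\kappa)=\Pr[D(\kappa,\Enc(0))=1]-\Pr[D(\kappa,\Enc(1))=1].$$
Using $O(\lambda/\epsilon^2)$ samples, we can estimate $\Delta(\kappa)$ with error less than $\epsilon/4$, except with probability $\exp(-\lambda)$.

Suppose that the $j$th key is blind. Then the $j$th entry of \eqref{eq:enc} is a uniform $e$th power, whatever $b_j$ may be, and the remaining $b_i$ are jointly uniform, whatever $b$ may be. Hence $\Delta(\kappa)=0$ whenever $\kappa$ contains a blind key.

Call $\kappa$ weak if $|\Delta(\kappa)|\ge\epsilon/2$. For a random public key, $|\Delta|$ is at most $1$ and has mean at least $\epsilon$, so $\kappa$ is weak with probability at least $\epsilon/2$. Call a key in the support of $\mathcal{K}_\chi$ heavy if, for at least one of the $\rho$ positions of type $\chi$, a random public key conditioned to have this key in that position is weak with probability at least $\epsilon/4\rho$.

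Let $\delta=\lambda/\rho$. We claim that a sample from $\mathcal{K}_\chi$ is heavy with probability at least $1-\delta$. If not, the probability that all $\rho$ keys of type $\chi$ are heavy is at most $(1-\delta)^\rho\le\exp(-\lambda)$. For each of these positions, the probability that its key is not heavy and $\kappa$ is weak is at most $\epsilon/4\rho$. Thus $\kappa$ is weak with probability at most $\exp(-\lambda)+\epsilon/4<\epsilon/2$, a contradiction.

We test a given key of type $\chi$ as follows. Place it in each of the $\rho$ positions in turn. For each, fill the other positions with fresh samples $\lceil4\rho\lambda/\epsilon\rceil$ times, and estimate $\Delta$ each time. Accept if some estimate has absolute value at least $\epsilon/4$. Except with negligible probability, a heavy key is accepted and a blind key is rejected.

Given $N$, we test $\lambda$ independent samples $S(\chi,N)$ for each $\chi$. We put $\chi$ in $\mathcal{Y}$ if at least a quarter of them are accepted.

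For random $N$, the key $S(\chi,N)$ is valid but not heavy with probability at most $\delta$. By Markov's inequality, outside a set of $N$ of measure $8\delta|\X|=\lambda^{-2}$, this probability conditioned on $N$ is at most $1/8$ for every $\chi$. Fix such an $N$. For $\chi$ as in the first condition, a sample is accepted with probability at least $3/8-o(1)$. For $\chi$ as in the second, it is accepted with probability at most $1/8+o(1)$. By Hoeffding's inequality, all of these $\chi$ are classified correctly except with negligible probability.
\end{proof}

\section{Homomorphic Encryption from Factoring}

Take $L=\lambda$ and $\X=\X_1$. Let $S(\chi,N)$ output
$$R=\OO_\chi/N\OO_\chi,\qquad u=\gamma^{\theta_\chi},$$
with $\gamma$ uniform in $R^*$. Declare a key valid if it is not blind.

By \eqref{eq:split}, a unit $x$ is an $e$th power modulo $p$ exactly when $x^{(p^f-1)/e}\equiv1\bmod p$, and similarly for $q$. So $e$th powers in $R$ can be recognized efficiently given $p$ and $q$. By Lemma~\ref{lem:power}, the key is valid with probability at least $1/2$ if $\chi(p)=1$ or $\chi(q)=1$, and it is always blind otherwise. Together with the first part of Theorem~\ref{thm:union}, this shows that we have a key family.

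The following statement contains the first assertion of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:he}
The combined system of this key family is a homomorphic cryptosystem over $\Z/e\Z$. Under Assumption F it is secure, uniformly for primes $e\le\lambda$.
\end{theorem}
\begin{proof}
The secret key consists of the factors of the $J$ moduli. Let
$$\mathcal{C}=\prod_{j=1}^J\langle u_j\rangle(R_j^*)^e.$$
Since $e$ is prime and the keys are valid, $u_j$ has order $e$ modulo $(R_j^*)^e$. For $(y_j)\in\mathcal{C}$ there is thus a unique $b_j\in\Z/e\Z$ such that $y_ju_j^{-b_j}$ is an $e$th power, and the secret key finds it in at most $e$ trials. Define $\Dec((y_j))=\sum b_j$. This is a surjective homomorphism, and \eqref{eq:enc} is uniform on $\Dec^{-1}(b)$.

Suppose that an efficient algorithm has advantage at least $\lambda^{-c}$ for infinitely many pairs $(\lambda,e)$. For such a pair and a random $e$-modulus $N$, Proposition~\ref{prop:amp} computes
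$$\mathcal{Y}=\{\chi\in\X_1:\chi(p)=1\text{ or }\chi(q)=1\}$$
with probability at least $1-2L^{-2}$. By Theorem~\ref{thm:union}, we then factor $N$ with probability at least $1/\log L-2L^{-2}$.

By the Siegel--Walfisz theorem, a random RSA modulus is an $e$-modulus with probability $\gg e^{-2}\ge L^{-2}$. Given an RSA modulus, we run the procedure above, within its time bound, for every prime $e\le L$. This takes polynomial time, and it succeeds with probability $\gg1/(L^2\log L)$ for infinitely many $L$, contrary to Assumption F.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to give the retrieval protocol, which is that of Kushilevitz and Ostrovsky \cite{ko97}. Take $e=2$, and let $B=\lambda^{O(1)}$ be the length of a ciphertext. Given encryptions $y_1,\dots,y_k$ of the coordinates of the $i$th unit vector, and a string $x\in\{0,1\}^k$, anyone can compute $\prod y_j^{x_j}$, which decrypts to $x_i$.

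Arrange the database as a $d$-dimensional array of side $k=\lceil n^{1/d}\rceil$. The client sends a public key and $d$ encrypted unit vectors, one for each coordinate of its index. The server applies the operation above along the first axis, which leaves an array of dimension $d-1$ with $B$-bit entries. It repeats this along each remaining axis, treating each bit of the entries separately, and returns the final $B^d$ bits. The client decrypts $d$ times. The communication is $dkB+B^d+\lambda^{O(1)}$. Privacy follows from Theorem~\ref{thm:he} by changing the $dk$ ciphertexts one at a time.
\end{proof}

\section{Lossy Trapdoor Functions}

For Theorem~\ref{thm:second} we construct groups that satisfy the subgroup indistinguishability assumption of Brakerski and Goldwasser \cite{bg}. Membership in these groups need not be efficiently decidable, and we will not require it.

\begin{theorem}\label{thm:group}
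Under Assumption F$^+$, an efficient algorithm generates descriptions of finite abelian groups
$$G=\langle h\rangle\times G_0,$$
where $h$ is a given element of order $2$ and $G_0$ has odd order, with the following properties. Elements have unique encodings of length $B=\lambda^{O(1)}$. Given the description, one can efficiently multiply in $G$ and sample $G_0$ uniformly, and the uniform distributions on $G_0$ and $hG_0$ are indistinguishable.
\end{theorem}
\begin{proof}
Let $L$ be the largest integer with $L^{\lceil\log_2\log_2L\rceil}\le\lambda$. The bounds $\lambda^{O(1)}$ and $L^{O(\log\log L)}$ are then interchangeable. Take $e=2$ and $\X=\X_2$. Let $S(\chi,N)$ output $(R,-1)$, with $R$ as in Lemma~\ref{lem:minus}, and declare this key valid if $\chi(p)\ne1$ and $\chi(q)\ne1$. By the first parts of Lemma~\ref{lem:minus} and Theorem~\ref{thm:both}, this is a key family.

The description of $G$ is a public key of the combined system. Let $T$ be the group of vectors in $\{\pm1\}^J$ with an even number of minus signs, and put
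$$G=\Bigl(\prod_{j=1}^J\pm(R_j^*)^2\Bigr)\Big/T.$$
Let $G_0$ be the image of $\prod(R_j^*)^2$, and let $h$ be the image of $(-1,1,\dots,1)$. Each $(R_j^*)^2$ has odd order, so $G=\langle h\rangle\times G_0$ as stated. Every class has exactly one representative $(y_j)$ in which $y_j$ precedes $-y_j$ lexicographically for all $j\ge2$, and we use this as its encoding. The image of $\Enc(b)$ in $G$ is uniform on $h^bG_0$.

Suppose that an efficient algorithm distinguishes the two cosets with advantage $\lambda^{-c}$ for infinitely many $\lambda$. It then distinguishes $\Enc(0)$ from $\Enc(1)$. For such a $\lambda$ and a random $2$-modulus $N$, apply Proposition~\ref{prop:amp} and Lemma~\ref{lem:minus}. With probability $1-o(1)$, we obtain a set $\mathcal{Y}$ that contains every $\chi$ with $\chi(p)\ne1$ and $\chi(q)\ne1$, and no $\chi$ with $\chi(p)=\chi(q)=1$. A character with $\chi(N)=1$ falls into one of these two cases. Hence
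$$\{\chi\in\X_2\setminus\mathcal{Y}:\chi(N)=1\}=\{\chi\in\X_2:\chi(p)=\chi(q)=1\},$$
and Theorem~\ref{thm:both} factors $N$.

Given an RSA modulus of size $L$, we do this for every $\lambda$ corresponding to $L$. The total time is $L^{O(\log\log L)}$. For infinitely many $L$ the probability of success is at least $1/4-o(1)$, contrary to Assumption F$^+$.
\end{proof}

The rest of the argument carries known constructions over to these groups. The following matrix encoding and its analysis come from \cite{pw}, \cite{bg} and \cite{ho}.

For a $k\times k'$ matrix $W$ over $\F_2$, with $k,k'\le\lambda^{O(1)}$, choose $g_1,\dots,g_{k'}$ uniformly from $G_0$ and integers $a_1,\dots,a_k$ uniformly from $[1,2^{B+\lambda}]$. The {\bf encoding} of $W$ consists of the description of $G$, the $g_j$, and the elements
$$g_{ij}=h^{W_{ij}}g_j^{a_i}.$$

\begin{lemma}\label{lem:matrix}
Under Assumption F$^+$, the encoding of any matrix $W$ chosen by an attacker is indistinguishable from the encoding of the zero matrix of the same size.
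\end{lemma}
\begin{proof}
It is enough to replace one row at a time by zero. Let the $i$th row be $(w_j)$. In either of the two encodings being compared, everything else is computed efficiently from $G$ and the $g_j$. By Theorem~\ref{thm:group}, we may therefore draw each $g_j$ from $h^{w_j}G_0$ instead of $G_0$, at negligible cost. Now $g_j^{|G_0|}=h^{w_j}$, because $|G_0|$ is odd. So replacing $a_i$ by $a_i+|G_0|$ turns one encoding into the other. Since $|G_0|\le2^B$, this shift changes the distribution of $a_i$ by at most $2^{-\lambda}$ in total variation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
We use the trapdoor hash function of D\"ottling, Garg, Ishai, Malavolta, Mour and Ostrovsky \cite{tdh}. For $y\in G$, let $\sgn(y)\in\F_2$ be $0$ if $y$ precedes $hy$ lexicographically, and $1$ otherwise. Then $\sgn(hy)=\sgn(y)+1$. Given the encoding of $W$ and a string $x\in\{0,1\}^{k'}$, put
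$$y_0=\prod_jg_j^{x_j},\qquad y_i=\prod_jg_{ij}^{x_j}=h^{(Wx)_i}y_0^{a_i},$$
and
$$H_W(x)=\bigl(y_0,\sgn(y_1),\dots,\sgn(y_k)\bigr).$$
This string has $k+B$ bits. Anyone who knows the $a_i$ recovers $Wx$ from it, since $(Wx)_i=\sgn(y_i)+\sgn(y_0^{a_i})$.

If $W$ is the identity matrix, then $H_W$ is injective and the $a_i$ are a trapdoor. If $W=0$, then $H_W(x)$ is determined by $y_0$, so it takes at most $2^B$ values. By Lemma~\ref{lem:matrix}, we have lossy trapdoor functions with leakage $B$.

For retrieval we use the recursion of Ishai and Paskin \cite{ip}, as in \cite{tdh}. Pad the database to length $2^d$, where $d=\lceil\log_2n\rceil$. For $1\le\nu\le d$, let $k_\nu=1+(\nu-1)B$. Let $W_\nu$ be the $k_\nu\times2k_\nu$ matrix $(I\;\;0)$ or $(0\;\;I)$, according to the $\nu$th least significant bit of the client's index, counted from zero. The client sends independent encodings of $W_1,\dots,W_d$, which hide the index by Lemma~\ref{lem:matrix}.

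At stage $\nu$ the server holds a list of $k_\nu$-bit strings. It groups them in consecutive pairs and applies $H_{W_\nu}$ to each pair. This leaves half as many strings, each of length $k_\nu+B$. After $d$ stages it returns the one remaining string, which has $1+dB$ bits. From this the client recovers the selected input of stage $d$, then that of stage $d-1$, and so on down to the required bit. The query contains $O(d^3B^2)$ group elements and $d$ group descriptions, so the communication is $(\lambda\log n)^{O(1)}$.
\end{proof}

\end{document}
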